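\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\NN{\mathbb{N}}
\def\CCI{\hat{\CC}}
\def\PP{\mathbf{P}}
\def\EE{\mathbf{E}}
\def\g{\gamma}
\def\G{\Gamma}
\def\GN{\Gamma^{\NN}}
\def\ve{\varepsilon}
\def\LL{\mathcal{L}}
\def\XX{\mathcal{X}}
\def\crad{\chi_{\rm rad}}
\def\crel{\chi_{\rm rel}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\begin{document}
\title{Schramm--Loewner evolution in the Julia sets\\ of random polynomial dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

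\begin{abstract}
We study random compositions of polynomials with a common parabolic fixed point, when the quadratic coefficient has mean zero. We show that the Schramm--Loewner evolution arises as the scaling limit of their Julia sets. For instance, if the signs in $z\mapsto z\pm\ve z^{2}$ are chosen by a fair coin, then as $\ve\to0$ the Julia set converges in law, in the Hausdorff metric, to the union of an SLE$_2$ curve and its mirror image. Every SLE$_\kappa$ is obtained in this way from two polynomials of degree at most three. For $\kappa\ne8$ the result is almost sure: the Julia set is tangent to a single SLE curve and its mirror image, with a power-law error. For $\kappa<4$ and $\kappa>8$ we need neither independence nor any assumption on the global dynamics. Consequently SLE also describes almost every slice, over an interval, of the filled-in Julia sets of explicit holomorphic endomorphisms of $\mathbb{P}^2$. Every $\kappa<4$ occurs for a postcritically bounded polynomial semigroup. For non-real coefficients we obtain Loewner evolutions driven by complex Brownian motion.
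\end{abstract}

\tableofcontents

\section{Introduction}
The study of random iteration of holomorphic maps goes back to Forn\ae ss and Sibony (\cite{FS}), and that of semigroups of rational maps to Hinkkanen and Martin (\cite{HM}). In \cite{S1}, Sumi combined the two theories in order to find out what a typical random Julia set looks like, and which of its features are impossible for a single polynomial. We begin with the basic notation.

\begin{df}
Let Poly$_{\deg\ge2}$ be the space of polynomials of degree at least two, with the topology of uniform convergence on the Riemann sphere $\CCI$. Let $\G$ be a compact subset of this space. For $\g=(\g_1,\g_2,\ldots)\in\GN$ we put $f_{\g,n}=\g_n\circ\cdots\circ\g_1$. The {\bf Fatou set} $F_\g$ is the set of normality of $\{f_{\g,n}\}_{n}$, and the {\bf Julia set} is $J_\g=\CCI\setminus F_\g$. The shift on $\GN$ is denoted by $\sigma$. We write $G$ for the semigroup generated by $\G$, and $F(G)$ for its set of normality. The semigroup $G$ is {\bf postcritically bounded} if the finite critical values of its elements form a bounded set.
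\end{df}

For postcritically bounded $G$, the paper \cite{S1} describes almost every $J_\g$ when $G$ is semi-hyperbolic or has a disconnected Julia set. For example, $J_\g$ can be almost surely a Jordan curve which is not a quasicircle. Sumi later developed a general theory for systems in which every point can be sent into $F(G)$ (\cite{S3,S4}), and extended it to common fixed points with non-zero Lyapunov exponent (\cite{S5}). A common parabolic fixed point falls outside all of these results. Guerini and Peters (\cite{GP}) studied when a neutral common fixed point lies in the random Fatou set. We consider the shape of $J_\g$ when it does not.

\begin{ques}
Suppose that all elements of $\G$ have the form $z+az^2+bz^3+\cdots$. What does $J_\g$ look like near $0$?
\end{ques}

For a single map with $a\ne0$, the Leau--Fatou flower theorem says that the Julia set is tangent to a half-line. If $a$ is random with mean zero, the answer is quite different. It is given by the {\bf Schramm--Loewner evolution} SLE$_\kappa$ (\cite{Sc}), the family of random fractal curves which describes the interfaces of critical planar lattice models.

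\begin{ex}\label{cubic}
Let $b<1$, and at each step choose one of the maps
\[ z+z^2+bz^3,\qquad z-z^2+bz^3 \]
by tossing a fair coin. As $\ve\to0$, the set $\ve^{-1}J_\g$ converges in law to the union of a chordal SLE$_\kappa$ curve and its complex conjugate, where $\kappa=2/(1-b)$. For $b=0$, the set $\ve^{-1}J_\g$ is the Julia set of the random iteration of $z\pm\ve z^2$. The limit is then SLE$_2$, which is also the scaling limit of loop-erased random walk (\cite{LSW}).
\end{ex}

We prove this for general systems, in an almost sure form (cf.\ Theorem~\ref{slethm}). The value of $\kappa$ depends only on two averages of the $3$-jets at the fixed point. If these jets are not real, SLE is replaced by a Loewner evolution driven by complex Brownian motion (cf.\ Theorem~\ref{genthm}). The statistics of SLE can be read off from one typical Julia set by zooming in (cf.\ Corollary~\ref{zoom}). Moreover, the randomness can be supplied by a deterministic chaotic map. Thus SLE$_{8/3}$ appears in the dynamics of the single polynomial map
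\[ (x,z)\mapsto (x^3-3x,\ z+xz^2+z^3/2) \]
of $\CC^2$ (cf.\ Theorem~\ref{p2thm}). The phenomenon also occurs within the class of postcritically bounded semigroups (cf.\ Proposition~\ref{pcb}).

The starting point is that in the coordinate $w=-1/z$ our maps become
\[ w\mapsto w+a+\frac{a^2-b}{w}+O(|w|^{-2}), \]
which is an Euler scheme for the centered Loewner equation. This alone does not locate $J_\g$. The maps are not univalent, the scheme breaks down near $w=0$, and the Julia set depends on the whole infinite future. We show that the distances from a point to the Julia set and to the Loewner trace are both determined, up to a logarithmic factor, by one quantity attached to the orbit of that point (Proposition~\ref{key}).

We use several ideas from the theory of SLE. Estimating the distance to the trace by the derivative of the flow along one orbit is due to Rohde and Schramm (\cite{RS}). Gwynne and Pfeffer (\cite{GwP}) studied Loewner evolutions driven by complex Brownian motion, and described their phases by means of an angular diffusion, as we do below. Approximations of SLE by compositions of conformal slit maps were studied by Bauer (\cite{Ba}) and Tran (\cite{T}). On the real line, recursions of the above type and their Bessel limits go back to Lamperti (\cite{La}). To our knowledge, SLE has not previously been obtained from Julia sets.

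The main results are stated in Section~\ref{Main}. Section~\ref{Tools} contains the tools, and Section~\ref{Proofs} the proofs.

\section{Main results}\label{Main}
From now on, $\G$ is a compact subset of Poly$_{\deg\ge2}$ all of whose elements have the form
\[ h(z)=z+a(h)z^2+b(h)z^3+\cdots. \]
We put $q(h)=a(h)^2-b(h)$, so that $-6q(h)$ is the Schwarzian derivative of $h$ at $0$. We write $D(z,r)$ for a Euclidean disc and $\dist$ for Euclidean distance. The space of non-empty compact subsets of $\CCI$ carries the spherical Hausdorff metric.

\subsection{Brownian sequences and Loewner traces}
By a Brownian motion we mean a centered Brownian motion $B$ in $\CC=\RR^2$ with $B_0=0$ and any non-zero covariance matrix. In particular $B$ may be real. We put $v=\EE(B_1^2)\in\CC$.

\begin{df}
Let $\beta\in\CC$, and let $\g$ be a random element of $\GN$ defined on the same probability space as $B$. We call $\g$ a {\bf Brownian sequence of type $(B,\beta)$} if there is a constant $\lambda\in(0,1/2)$ such that almost surely
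\begin{equation}\label{asip}
\sum_{j\le t}a(\g_j)=B_t+O(t^{1/2-\lambda}),\qquad
\sum_{j\le t}q(\g_j)=\beta t+O(t^{1-\lambda})\qquad(t\to\infty).
\end{equation}
\end{df}

\begin{rem}\label{iid}
Let $\tau$ be a Borel probability measure with support $\G$, such that $\int a\,d\tau=0$ and $a\not\equiv0$ on $\G$. Let the $\g_j$ be independent with law $\tau$. On a suitable probability space, $\g$ is then a Brownian sequence of type $(B,\beta)$, where $B_1$ has the covariance of $a$ and $\beta=\int q\,d\tau$. The first half of (\ref{asip}) is the strong approximation theorem for bounded independent identically distributed variables (\cite{KMT} on the line, \cite{E} in the plane). The second half follows from the law of the iterated logarithm. We refer to this situation as the {\bf i.i.d.\ case}.
\end{rem}

\begin{df}
For $w\in\CC\setminus\{0\}$, let $Z_t(w)$, $0\le t<T(w)\le\infty$, be the maximal non-vanishing solution of
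\begin{equation}\label{loewner}
dZ_t=\frac{\beta}{Z_t}\,dt+dB_t,\qquad Z_0=w.
\end{equation}
This is an ordinary differential equation for $Z_t-B_t$. We put $T(0)=0$ and
\[ K_t=\{w\in\CC\mid T(w)\le t\},\qquad L=\overline{\bigcup_{t\ge0}\partial K_t}\subset\CC. \]
The compact set $\LL=\{-1/w\mid w\in L\}\cup\{0\}\subset\CCI$ is called the {\bf Loewner trace} of $(B,\beta)$. By Brownian scaling, $r\LL$ has the same law as $\LL$ for each $r>0$.
\end{df}

\begin{rem}\label{slerem}
Suppose that $B$ is real and $\beta>0$. Up to a linear change of time, $Z_t-B_t$ is the chordal SLE$_\kappa$ flow with
\begin{equation}\label{kappa}
\kappa=2v/\beta.
\end{equation}
By \cite{RS}, and \cite{LSW} for $\kappa=8$, this flow is generated by a curve from $0$ to $\infty$ in the closed upper half-plane. The set $L$ is the union of this curve and its mirror image. Hence
\[ \LL=\eta\cup\{\bar z\mid z\in\eta\}, \]
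where $\eta$ is an SLE$_\kappa$ curve from $\infty$ to $0$ in the upper half-plane. The curve $\eta$ is simple for $\kappa\le4$, and $\LL=\CCI$ for $\kappa\ge8$.
\end{rem}

\begin{df}
Two compact subsets of $\CCI$ containing $0$ are {\bf tangent} if there is a $\delta>0$ such that each point $z$ of either set with $|z|$ small enough lies within distance $|z|^{1+\delta}$ of the other set. We denote by $U_\g$ the {\bf basin of $0$}, that is, the largest open set on which $f_{\g,n}\to0$ locally uniformly.
\end{df}

In one range of parameters, orbits return from $0$ to the unit scale, and we need a condition on the global dynamics.

\begin{df}
In the i.i.d.\ case, we say that {\bf condition (H)} holds if, for $\XX=\RR$ or for $\XX=\CC$, we have $h(\XX)\subset\XX$ for all $h\in\G$ and both of the following.
\begin{enumerate}
\item For each $z\in\XX\setminus\{0\}$ there is a $g\in G$ with $g(z)\in F(G)$.
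\item For some $\alpha>0$, the function $z\mapsto\int|h(z)|^{-\alpha}d\tau(h)$ is locally bounded on $\XX\setminus\{0\}$.
\end{enumerate}
\end{df}

\subsection{Scaling limits of Julia sets}\label{limits}
The results of this subsection are proved in Section~\ref{pflimits}.

\begin{thm}\label{slethm}
Let $\g$ be a Brownian sequence of type $(B,\beta)$, where $B$ is real and $\beta>0$. Let $\kappa$ be given by (\ref{kappa}), so that $\LL$ is the union of an {\em SLE}$_\kappa$ curve and its mirror image. Then we have the following.
\begin{enumerate}
\item If $\kappa<4$, then almost surely both $J_\g$ and $\CCI\setminus U_\g$ are tangent to $\LL$. Moreover, $\PP(z\in U_\g)\to1$ as $z\to0$.
\item If $4\le\kappa<8$, we are in the i.i.d.\ case, and {\em (H)} holds, then almost surely $J_\g$ is tangent to $\LL$.
\item If $\kappa>8$, then almost surely $J_\g$ is tangent to $\LL=\CCI$.
\item In each of these cases, and also when $\kappa=8$, the set $\ve^{-1}J_\g$ converges in law to $\LL$ as $\ve\to0$.
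\end{enumerate}
\end{thm}

We deduce this from a result for arbitrary $B$ and $\beta$. Put $\mu=\beta-v/2$. The {\bf angular diffusion} is the diffusion on $\RR/2\pi\mathbb{Z}$ given by
\begin{equation}\label{angle}
d\theta=\im(\mu e^{-2i\theta})\,du+\im(e^{-i\theta}dW_u),
\end{equation}
where $W$ has the same law as $B$. For a stationary probability measure $m$ of this diffusion, we define the {\bf radial} and {\bf relative exponents}
\[ \crad(m)=\int\re(\mu e^{-2i\theta})\,dm,\qquad
\crel(m)=-\int\re((\mu+\beta)e^{-2i\theta})\,dm. \]
An inequality such as ``$\crel<0$'' means that it holds for every stationary $m$.

\begin{thm}\label{genthm}
Let $\g$ be a Brownian sequence of type $(B,\beta)$. Suppose that one of the following holds.
\begin{enumerate}
\item[{\em (I)}] $\crel<0$ and $\crad>0$.
\item[{\em (II)}] $\crel<0$, we are in the i.i.d.\ case, and {\em (H)} holds.
\item[{\em (III)}] $\crel>0$.
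\end{enumerate}
Then almost surely $J_\g$ is tangent to $\LL$, and $\ve^{-1}J_\g$ converges in law to $\LL$ as $\ve\to0$. In case {\em (I)}, the set $\CCI\setminus U_\g$ is also almost surely tangent to $\LL$, and $\PP(z\in U_\g)\to1$ as $z\to0$.
\end{thm}

\begin{cor}\label{zoom}
Under the assumptions of Theorem~\ref{genthm}, almost surely both of the following hold.
\begin{enumerate}
\item For every continuous function $\Phi$ on the space of non-empty compact subsets of $\CCI$,
\begin{equation}\label{zoomeq}
\lim_{S\to\infty}\frac1S\int_0^S\Phi(e^sJ_\g)\,ds=\EE\,\Phi(\LL).
\end{equation}
\item If $f_{\g,n}(z_0)=0$ and $f_{\g,n}'(z_0)\ne0$, then $f_{\g,n}'(z_0)(J_\g-z_0)$ is tangent to $\LL$.
\end{enumerate}
\end{cor}

\begin{rem}
These results concern sets, and we make no claim about parameterized curves. We do not determine the limit for $4\le\kappa<8$ without (H). Apart from $\kappa=8$, we do not treat the case in which $\crel(m)=0$ for some $m$.
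\end{rem}

\subsection{Endomorphisms of $\mathbb{P}^2$ and postcritically bounded semigroups}\label{examples}
The results of this subsection are proved in Section~\ref{pfexamples}. In the first one, the dynamical system is deterministic.

\begin{thm}\label{p2thm}
Let $b\in(-\infty,0)\cup(0,1)\cup(3/2,2)$. The map
\[ F(x,z)=(x^3-3x,\ z+xz^2+bz^3) \]
extends to a holomorphic endomorphism of $\mathbb{P}^2$. Let $J_x$ be the boundary of the set of $z\in\CC$ for which $(x,z)$ has a bounded orbit under $F$. Then for Lebesgue almost every $x\in[-2,2]$, formula (\ref{zoomeq}) holds with $J_x$ in place of $J_\g$, where $\LL$ is the union of an {\em SLE}$_\kappa$ curve and its mirror image, and $\kappa=4/(2-b)$.
\end{thm}

\begin{prop}\label{pcb}
For each $\kappa\in(0,4)$ there is a postcritically bounded semigroup with two generators such that statement 1 of Theorem~\ref{slethm} applies, with this $\kappa$, when the generators are chosen by a fair coin. All the Julia sets $J_\g$ of this system are connected.
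\end{prop}

\begin{ex}
Suppose that $B$ is rotation invariant and $\beta\ne0$. Then $\mu=\beta$, and the unique stationary measure has density proportional to $\exp(2\re(\beta e^{-2i\theta})/\EE|B_1|^2)$. Hence $\crad>0$ and $\crel=-2\crad<0$, and we are in case (I). This applies to the maps $z+az^2+z^3$, where $a$ is a uniformly chosen cube root of unity.
\end{ex}

\section{Tools}\label{Tools}
The letter $C$ denotes positive non-random constants which may change from line to line.

\subsection{Julia sets in the coordinate $w=-1/z$}
For $h\in\G$ we put $H(w)=-1/h(-1/w)$. We fix a large $R$. Uniformly in $h\in\G$ and $|w|\ge R/2$, we have
\begin{equation}\label{expand}
H(w)=w+a+\frac qw+O(|w|^{-2}),\quad H'(w)=1-\frac q{w^2}+O(|w|^{-3}),\quad H''(w)=O(|w|^{-3}).
\end{equation}

\noindent{\bf Notation:} We put $H_n(w)=-1/f_{\g,n}(-1/w)$ and $J^*_\g=\{-1/z\mid z\in J_\g\}$. For a given starting point $w$, we write
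\[ w_n=H_n(w),\qquad e_n=\frac{|w|\,|H_n'(w)|}{|w_n|}. \]

We use the following facts from \cite[Lemma 3.4]{S1}. We have $J_\g=f_{\g,n}^{-1}(J_{\sigma^n\g})$. Each $J_\g$ is a non-empty perfect set, equal to the boundary of the set of points with bounded orbit. The map $\g\mapsto J_\g$ is lower semicontinuous. Since $\GN$ is compact, it follows that every $J_\g$ contains three points whose mutual spherical distances exceed a fixed positive constant.

For a Brownian sequence, $f_{\g,n}''(0)=2\sum_{j\le n}a(\g_j)$ is almost surely unbounded by (\ref{asip}). Hence $0\in J_\g$ almost surely.

\begin{lem}\label{upper}
If $0\in J_\g$ and $1\le|w_n|<\infty$, then $\dist(w,J_\g^*)\le C|w|/e_n$.
\end{lem}
\begin{proof}
We first show that there is an $A>1$ such that, whenever $0\in J_\g$ and $r\le1$, the set $J_\g$ meets the annulus $\{r/A<|z|<r\}$. This is a case of the uniform perfectness of fiberwise Julia sets (\cite{S2}), and we recall the argument.

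Suppose that the annulus misses $J_\g$. On it, each $f_{\g,n}$ omits three uniformly separated values. If $A$ is large, the core circle has small hyperbolic length in the annulus, so all its images have small spherical diameter by Montel's theorem. Let $\Delta$ be the disc bounded by the core circle. If $f_{\g,n}(\Delta)\subset D(0,1)$, then $f_{\g,n+1}(\overline\Delta)$ lies in a fixed bounded set. By the maximum principle it has Euclidean diameter less than $1$, and it contains $0$. By induction, $f_{\g,n}(\Delta)\subset D(0,1)$ for all $n$. This contradicts $0\in J_\g$.

We apply this to $\sigma^n\g$. The set $J^*_{\sigma^n\g}$ contains $\infty$, and points $p_1,p_2$ with $1<|p_1/w_n|<A$ and $2A<|p_2/w_n|<2A^2$. Let $d=\dist(w,J_\g^*)$. On the unit disc, $\zeta\mapsto H_n(w+d\zeta)/w_n$ omits $\infty$, $p_1/w_n$ and $p_2/w_n$, and it sends $0$ to $1$. By Montel's theorem its derivative at $0$ is bounded by a constant.
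\end{proof}

\subsection{The motion of one point under the Loewner flow}
Fix $w\ne0$, and write $Z_t=Z_t(w)$. The map $Z_t(\cdot)$ is univalent and non-vanishing on the open set $\CC\setminus K_t$, with derivative $Z_t'=\exp(-\beta\int_0^tZ_s^{-2}ds)$. We put
\[ E_t=\frac{|w|\,|Z_t'|}{|Z_t|},\qquad u(t)=\int_0^t\frac{ds}{|Z_s|^2}. \]
For $t<T(w)$, the disc $D(w,\dist(w,L))$ misses $\partial K_t$ and hence $K_t$. Koebe's one-quarter theorem gives
\begin{equation}\label{koebe}
\dist(w,L)\le4|w|/E_t.
\end{equation}

We call $u$ the {\bf clock}, denote its inverse by $t(u)$, and write $Z[u]=Z_{t(u)}$, $E[u]=E_{t(u)}$ and $\theta=\arg Z[u]$. It\^o's formula gives $d\log Z_t=\mu Z_t^{-2}dt+Z_t^{-1}dB_t$.

Almost surely the clock tends to infinity as $t\uparrow T(w)$. Indeed, otherwise $\log Z_t$ would converge. This would force $T(w)=\infty$, and then the integral defining $u$ would diverge.

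By L\'evy's theorem, $W_u=\int_0^{t(u)}|Z_s|^{-1}dB_s$ has the same law as $B$. Thus $\theta$ satisfies (\ref{angle}), and
\begin{equation}\label{logs}
\begin{split}
d\log|Z[u]|&=\re(\mu e^{-2i\theta})\,du+\re(e^{-i\theta}dW_u),\\
d\log E[u]&=-\re((\mu+\beta)e^{-2i\theta})\,du-\re(e^{-i\theta}dW_u).
\end{split}
\end{equation}
Let $\mathcal{A}$ be the generator of (\ref{angle}).

\begin{lem}\label{poisson}
Let $\psi$ be a smooth function on the circle with $\int\psi\,dm<0$ for every stationary $m$. Then there is a smooth $\varphi$ with $\mathcal{A}\varphi+\psi<0$ everywhere.
\end{lem}
\begin{proof}
Let $P_u$ be the transition semigroup. It preserves smoothness, since the coefficients of (\ref{angle}) are smooth. For large $S$, the function $S^{-1}\int_0^SP_u\psi\,du$ is negative everywhere. Otherwise a limit of averaged transition measures would be a stationary $m$ with $\int\psi\,dm\ge0$. Integration by parts shows that this function equals $\mathcal{A}\varphi+\psi$, where $\varphi=\int_0^S(1-u/S)P_u\psi\,du$.
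\end{proof}

\begin{lem}\label{tempered}
There are constants $0<c<1<M$ such that for each $\ve>0$ there are $\delta,C>0$ with the following property. Let $N=|w|\ge2$ and $\ell(u)=u+\log N$. Outside an event of probability at most $CN^{-\delta}$, we have for all $0\le u\le u'$:
\begin{enumerate}
\item[{\em (a)}] $\bigl|\log|Z[u']/Z[u]|\bigr|\le M(u'-u)+\ve\ell(u)$;
\item[{\em (b)}] $\log|Z[u']/Z[u]|\ge c(u'-u)-\ve\ell(u)$, if $\crad>0$;
\item[{\em (c)}] $\log(E[u']/E[u])\le-c(u'-u)+\ve\ell(u)$, if $\crel<0$;
\item[{\em (d)}] $\log(E[u']/E[u])\ge c(u'-u)-\ve\ell(u)$, if $\crel>0$.
\end{enumerate}
\end{lem}
\begin{proof}
The drift of $\log|Z[u]|$ has modulus at most $|\mu|$, and we take $M=|\mu|+2$. In cases (b), (c), (d), we apply Lemma~\ref{poisson} to the drift of $-\log|Z|$, $\log E$, $-\log E$ respectively. After adding the bounded process $\varphi(\theta)$, the drift becomes at most $-2c$ for some $c\in(0,1)$.

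In each of the four cases, the martingale part $X$ satisfies $d\langle X\rangle\le C_1du$. The exponential martingale inequality gives, for $j=0,1,2,\ldots$,
\[ \PP\bigl(|X_{u'}-X_j|\ge c(u'-j)+\ve\ell(j)/3\ \mbox{ for some }u'\ge j\bigr)\le2e^{-2c\ve\ell(j)/(3C_1)}. \]
The sum over $j$ is at most $CN^{-\delta}$. Outside these events, taking $j=\lfloor u\rfloor$, we obtain $|X_{u'}-X_u|\le c(u'-u)+2c+2\ve\ell(u)/3$. For large $N$, the bounded terms are at most $\ve\ell(u)/3$. The remaining values of $N$ are covered by enlarging $C$.
\end{proof}

\begin{lem}\label{distortion}
There is a constant $c_0\in(0,1/4)$ with the following properties.
\begin{enumerate}
\item Let $I$ be a clock interval, possibly unbounded, with left endpoint $u_*$, and put $\tilde E[u]=E[u]/E[u_*]$. Suppose that
\begin{equation}\label{small}
r\Bigl(\sup_I\tilde E+\int_I\tilde E\,du\Bigr)\le c_0.
\end{equation}
Then every solution $V$ of the differential equation in (\ref{loewner}) with $|V/Z-1|\le r$ at time $t(u_*)$ exists throughout $t(I)$, and satisfies $|V/Z-1|\le2r\tilde E<1/2$ there.
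\item Suppose that $|w_j|\ge R$ for $j<n$, and that
\[ r\Bigl(\max_{j\le n}e_j+\sum_{j<n}e_j|w_j|^{-2}\Bigr)\le c_0. \]
Then $H_j(D(w,r|w|))\subset D(w_j,2re_j|w_j|)$ for all $j\le n$.
\end{enumerate}
\end{lem}
\begin{proof}
We may assume $V\ne Z$. We have
\[ \frac d{dt}\log\frac{V-Z}{Z'}=\frac{\beta(V-Z)}{Z^2V}. \]
As long as $|V/Z-1|\le2r\tilde E$, the integral of the modulus of the right side is at most $4|\beta|c_0$, which is less than $\log2$ for small $c_0$. So the inequality $|V/Z-1|\le2r\tilde E$ remains strict, and statement 1 follows by continuity.

By (\ref{expand}), if $|y-w_j|\le|w_j|/2$, then
\[ |H(y)-H(w_j)|\le|H'(w_j)|\,|y-w_j|\,\bigl(1+C|y-w_j|\,|w_j|^{-3}\bigr). \]
Statement 2 follows by induction on $j$, since the product of the last factors is at most $e^{2Cc_0}<2$.
\end{proof}

\subsection{Comparison of the two flows}
The next lemma uses only (\ref{asip}) and the continuity properties of $B$. It holds simultaneously for all solutions.

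\begin{lem}\label{compare}
There is a constant $\ve_0>0$ such that almost surely the following holds for all sufficiently large $N$. Let $0\le s<s'\le N^{2+\ve_0}$, and let $V$ be a solution of the differential equation in (\ref{loewner}) on $[s,s']$ with
\[ |V_t|\ge N,\qquad\int_s^{s'}|V_t|^{-2}dt\le\ve_0\log N. \]
Let $(y_n)_{n\ge\lfloor s\rfloor}$ be the orbit under $\g$, in the coordinate $w$, with $y_{\lfloor s\rfloor}=V_s$. Then for all $t\in[s,s']$,
\[ \Bigl|\frac{y_{\lfloor t\rfloor}}{V_t}-1\Bigr|\le N^{-\lambda/4},\qquad
\frac12\le\Bigl|\frac{dy_{\lfloor t\rfloor}}{dy_{\lfloor s\rfloor}}\exp\Bigl(\beta\int_s^tV_x^{-2}dx\Bigr)\Bigr|\le2. \]
\end{lem}
\begin{proof}
By the Borel--Cantelli lemma, almost surely
\[ |B_y-B_x|=O\bigl((1+y-x)^{1/2}\log(2+y)\bigr) \]
uniformly in $0\le x\le y$. For large $N$, the random constants here and in (\ref{asip}), as well as powers of $\log N$, are at most $N^{\ve_0}$. The implied constants in the exponents $O(\ve_0)$ below are not random.

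Write $q_j=q(\g_{j+1})$, and read $V_{\lfloor s\rfloor}$ as $V_s$. All sums are over $\lfloor s\rfloor\le j<\lfloor t\rfloor$. Divide $[s,t]$ into at most $N^{\lambda+O(\ve_0)}$ blocks of length at most $N^{2-\lambda}$. On each block, $V$ oscillates by at most $N^{1-\lambda/2+O(\ve_0)}$, and the sum of $q_j-\beta$ has modulus at most $N^{2-2\lambda+O(\ve_0)}$. Replacing $V$ by a constant on each block, we obtain
\begin{equation}\label{average}
\Bigl|\sum_jq_jV_j^{-k}-\beta\int_s^tV_x^{-k}dx\Bigr|\le N^{2-k-\lambda/2+O(\ve_0)}\qquad(k=1,2),
\end{equation}
and also $\sum_j|V_j|^{-2}\le2\ve_0\log N$.

Suppose that $|y_j-V_j|\le N/2$ for all $j<\lfloor t\rfloor$. We sum (\ref{expand}) along the orbit and subtract the integrated form of (\ref{loewner}). By (\ref{asip}) and (\ref{average}) with $k=1$,
\[ |y_{\lfloor t\rfloor}-V_t|\le N^{1-\lambda/2+O(\ve_0)}+C\sum_j\frac{|y_j-V_j|}{|V_j|^2}. \]
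The discrete Gronwall inequality gives $|y_{\lfloor t\rfloor}-V_t|\le N^{1-\lambda/2+O(\ve_0)}$. For small $\ve_0$, this closes the induction and proves the first estimate.

By (\ref{expand}), a logarithm of $dy_{\lfloor t\rfloor}/dy_{\lfloor s\rfloor}$ is $-\sum_j(q_jy_j^{-2}+O(|y_j|^{-3}))$. By the first estimate and (\ref{average}) with $k=2$, this equals $-\beta\int_s^tV_x^{-2}dx+o(1)$.
\end{proof}

\section{Proofs of the main results}\label{Proofs}
\subsection{Orbits which return to the unit scale}
This subsection is needed only in case (II).

\begin{lem}\label{return}
In case {\em (II)}, there are $\delta,C>0$ such that for all $z\in\XX\setminus\{0\}$ and $r>0$,
\[ \PP\bigl(D(z,r|z|)\cap J_\g\ne\emptyset\bigr)\le Cr^\delta. \]
\end{lem}
\begin{proof}
Put $w=-1/z$. Let $\nu_0\le\infty$ be the first $n\ge0$ with $|w_n|<R$, and put
\[ \mathcal{E}=\sup_{n\le\nu_0}e_n+\sum_{n<\nu_0}e_n|w_n|^{-2}. \]

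\noindent Claim: If $R$ is large, there is a $p\in(0,1)$ such that $\PP(\mathcal{E}>x)\le Cx^{-p}$ for all $x>0$, uniformly in $z$.

Let $\psi$ be the drift of $\log E$ in (\ref{logs}). By Lemma~\ref{poisson}, we can choose $\varphi$ with $\mathcal{A}\varphi+\psi\le-c_1<0$. Put $Y_n=\log e_n+\varphi(\arg w_n)$. By (\ref{expand}),
\[ \log\frac{H(w)}w=\frac aw+\frac{q-a^2/2}{w^2}+O(|w|^{-3}),\qquad\log H'(w)=-\frac q{w^2}+O(|w|^{-3}). \]
Here $a$ has mean zero and the covariance of $B_1$, and $q$ has mean $\beta$. Hence for $n<\nu_0$ the increment $Y_{n+1}-Y_n$ is $O(|w_n|^{-1})$. By Taylor's formula, its conditional mean given $\g_1,\ldots,\g_n$ is
\[ (\mathcal{A}\varphi+\psi)(\arg w_n)\,|w_n|^{-2}+O(|w_n|^{-3}). \]
For small $p$ and large $R$, the conditional mean of $e^{p(Y_{n+1}-Y_n)}$ is therefore at most $1-c_2|w_n|^{-2}$, where $c_2=pc_1/2$. So
\[ e^{pY_n}+c_2\sum_{j<n}e^{pY_j}|w_j|^{-2}, \]
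stopped at $\nu_0$, is a non-negative supermartingale. By the maximal inequality, outside an event of probability at most $Cx^{-p}$ we have
\[ \sup_{n\le\nu_0}e_n^p+\sum_{n<\nu_0}e_n^p|w_n|^{-2}\le x^p. \]
This gives $e_n\le x^{1-p}e_n^p$, and hence $\mathcal{E}\le x$. The claim is proved.

\medskip
The set $\{y\in\XX\mid|y|\ge1/R\}\cup\{\infty\}$ is compact, and $F(G)$ is a forward invariant open set containing $\infty$. By the first part of (H), there are $n_0\in\NN$ and $p_0,r_0>0$ such that
\begin{equation}\label{trap}
\PP\bigl(f_{\g,n_0}(D(y,r_0|y|))\subset F(G)\bigr)\ge p_0\qquad(y\in\XX,\ |y|\ge1/R).
\end{equation}
Fix a large $R_1$. For $y\ne0$, $h(y)\ne0$ and $r\le1$, we have
\[ h(D(y,r|y|))\subset D\bigl(h(y),k(h,y)\,r|h(y)|\bigr), \]
where $k(h,y)=C(1+|h(y)|^{-1})$ if $1/R\le|y|\le R_1$, and $k(h,y)=C$ otherwise. By the second part of (H), $\int k(h,y)^\alpha d\tau(h)$ is bounded on $\XX\setminus\{0\}$, and almost surely $z_n:=f_{\g,n}(z)\ne0$ for all $n$.

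Put $\nu=\nu_0+n_0$ and
\[ \Xi=C_2\,\mathcal{E}\prod_{\nu_0\le j<\nu}k(\g_{j+1},z_j)\ge1, \]
where $C_2$ is a large constant and the product is $1$ if $\nu_0=\infty$. By the claim and the strong Markov property, $\EE\,\Xi^{p'}\le C$ uniformly in $z$, where $p'=\min\{p/2,\alpha\}$.

Let $\Omega$ be the event that $\nu_0<\infty$ and that the next $n_0$ maps do not send $D(z_{\nu_0},r_0|z_{\nu_0}|)$ into $F(G)$. By (\ref{trap}), $\PP(\Omega)\le1-p_0$.

Suppose that $r\Xi\le1$. We apply statement 2 of Lemma~\ref{distortion} up to time $\nu_0$, noting that inversion changes a small relative radius by a factor of at most $2$. Off $\Omega$, the images of $D(z,r|z|)$ either stay bounded or enter $F(G)$, so this disc lies in $F_\g$. On $\Omega$, its image at time $\nu$ lies in $D(z_\nu,r\Xi|z_\nu|)$. Let $\phi(r)$ be the supremum over $z$ of the probability in the lemma. The strong Markov property gives
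\[ \phi(r)\le\sup_z\bigl(\PP(r\Xi>1)+\EE(1_\Omega\,\phi(r\Xi))\bigr). \]

By Jensen's inequality, we can choose $\delta>0$ with $\EE\,\Xi^\delta\le1+p_0/2$ for all $z$. Then $\EE(1_\Omega\Xi^\delta)\le1-p_0/2$. For $x>0$, put $A_x=\sup_{r>0}\phi(r)(r+x)^{-\delta}<\infty$. The last display yields $A_x\le2+(1-p_0/2)A_x$, so $A_x\le4/p_0$. Letting $x\to0$ completes the proof.
\end{proof}

\subsection{The distance from a point to the Julia set}
\begin{prop}\label{key}
Let $\g$ be a Brownian sequence, and let $\ve>0$ be small enough. For $N=|w|\ge2$, put
\[ E^*=\max\{E[u]\mid0\le u\le\sqrt\ve\log N\}\ge1. \]
There are $\delta,C>0$ and events $\Omega_w$ with $\PP(\Omega_w)\ge1-CN^{-\delta}$ such that almost surely, for every sufficiently large $w$ for which $\Omega_w$ occurs, we have the following.
\begin{enumerate}
\item Both $\dist(w,L)$ and $\dist(w,J_\g^*)$ are at most $CN/E^*$.
\item In cases {\em (I)} and {\em (II)}, the disc $\Delta=D(w,N/(CE^*\log N))$ misses both $L$ and $J_\g^*$. In case {\em (I)}, $H_n\to\infty$ uniformly on $\Delta$.
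\item In case {\em (III)}, $E^*\ge N^\delta$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Omega_w$ be the event on which the clock tends to infinity and the conclusions of Lemma~\ref{tempered} hold. In case (II) we will remove one more event from it. Define $u_k$ by
\[ \ell(u_k)=\ell_k:=(1+\sqrt\ve)^k\log N\qquad(k\ge0). \]
Thus $u_0=0$, $u_1=\sqrt\ve\log N$, and $I_k=[u_k,u_{k+1}]$ has length $\sqrt\ve\,\ell_k$. Put $N_k=\frac12\min_{u\in I_k}|Z[u]|$ and $n_k=\lfloor t(u_k)\rfloor$.

\medskip
\noindent Claim 1: Suppose that $k=0$ or $\crad>0$. Then $\log N_k\ge c\ell_k/2$. Moreover, Lemma~\ref{compare} applies, with $N_k$ in place of $N$, to every solution $V$ on $t(I_k)$ with $|V|\ge|Z|/2$.

The first assertion follows from Lemma~\ref{tempered} with $u=0$, using (a) if $k=0$ and (b) otherwise. By (a) for $u\in I_k$ and (b) for $u<u_k$, we have $|Z[u]|\le N_ke^{3M\sqrt\ve\,\ell_k}$ for all $u\le u_{k+1}$. Hence, for small $\ve$ and large $N$,
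\[ t(u_{k+1})=\int_0^{u_{k+1}}|Z[u]|^2du\le\ell_{k+1}N_k^2e^{6M\sqrt\ve\,\ell_k}\le N_k^{2+\ve_0}. \]
Finally, $\int_{t(I_k)}|V|^{-2}dt\le4\sqrt\ve\,\ell_k\le\ve_0\log N_k$. This proves Claim 1.

\medskip
Taking $k=0$ and $V=Z$, we obtain
\begin{equation}\label{first}
\Bigl|\frac{w_{\lfloor t\rfloor}}{Z_t}-1\Bigr|\le N^{-c\lambda/8},\qquad\frac14\le\frac{e_{\lfloor t\rfloor}}{E_t}\le4\qquad(0\le t\le t(u_1)).
\end{equation}
Statement 1 now follows from (\ref{koebe}) and Lemma~\ref{upper}, applied at a time when $E_t=E^*$. Statement 3 follows from (d), which gives $E[u_1]\ge N^{c\sqrt\ve-\ve}$.

It remains to prove statement 2, so we assume $\crel<0$. By (c),
\begin{equation}\label{decay}
E[u]\le N^{-3\ve}e^{-c(u-u_1)}\qquad(u\ge u_1).
\end{equation}
Hence $r_0=1/(CE^*\log N)$ satisfies (\ref{small}) on $[0,\infty)$ if $C$ is large. By Lemma~\ref{distortion}, for $y\in\Delta=D(w,r_0N)$ and $t<T(w)$ we have $|Z_t(y)/Z_t(w)-1|<1/2$. So $T$ is constant on $\Delta$. Thus $\Delta$ meets no $\partial K_t$, and $\Delta\cap L=\emptyset$.

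\medskip
\noindent Claim 2: In case (I), $H_n\to\infty$ uniformly on $\Delta$. In particular, $\Delta\cap J_\g^*=\emptyset$.

Put $r_k=e^{-2\ve\ell_k}$ for $k\ge1$. By (c), $E[u]/E[u_k]\le e^{\ve\ell_k}$ on $I_k$. So $r_k$ satisfies (\ref{small}) on $I_k$ for every $k\ge0$. Let $y\in\Delta$. We show by induction that
\[ |H_{n_k}(y)/Z[u_k]-1|\le r_k. \]
This is clear for $k=0$. Assume it for $k$, and let $V$ be the solution with value $H_{n_k}(y)$ at time $t(u_k)$. By Lemma~\ref{distortion}, $|V/Z-1|<1/2$ on $t(I_k)$. Combining Lemma~\ref{distortion}, (c) and Claim 1, we obtain
\[ \Bigl|\frac{H_{n_{k+1}}(y)}{Z[u_{k+1}]}-1\Bigr|\le2r_ke^{-(c\sqrt\ve-\ve)\ell_k}+2e^{-c\lambda\ell_k/8}\le r_{k+1}, \]
if $\ve$ is small and $N$ is large. This completes the induction. The same comparison gives $|H_n(y)|\ge N_k/2$ for $n_k\le n\le n_{k+1}$. Since $N_k\to\infty$, Claim 2 follows.

\medskip
\noindent Claim 3: In case (II), after removing from $\Omega_w$ an event of probability at most $CN^{-\delta}$, we have $\Delta\cap J_\g^*=\emptyset$.

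Let $\nu\le\infty$ be the first $n$ such that
\[ R\le|w_n|<\infty,\qquad e_n\le N^{-\ve},\qquad\dist(w_n,\XX)\le N^{-\ve}|w_n|. \]
This is a stopping time for the sequence $\g$ alone. If $\nu<\infty$, let $x$ be the point of $\XX$ nearest to $w_\nu$. We remove the event that $\nu<\infty$ and $D(x,10N^{-\ve}|x|)$ meets $J^*_{\sigma^\nu\g}$. By the strong Markov property and Lemma~\ref{return}, it has probability at most $CN^{-\delta}$ for some $\delta>0$.

We check that $\nu\le n_1$. If $\XX=\CC$, this follows from (\ref{first}) and (\ref{decay}). If $\XX=\RR$, then $B$ and $\beta$ are real. The point mass at $\theta=0$ is stationary, so $\crel<0$ implies $\beta>0$. Now
\[ |\im Z[u]|=|\im w|\,e^{-\beta u}\le N|Z'_{t(u)}|, \]
that is, $|\im Z[u]|\le E[u]\,|Z[u]|$. So (\ref{first}) and (\ref{decay}) again give $\nu\le n_1$.

By (\ref{first}), we have $|w_j|\ge R$ and $e_j\le4E^*$ for $j\le\nu$, and $\sum_{j<\nu}|w_j|^{-2}\le2u_1$. If the constant $C$ in $r_0$ is large, statement 2 of Lemma~\ref{distortion} gives
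\[ H_\nu(\Delta)\subset D(w_\nu,2N^{-\ve}|w_\nu|)\subset D(x,10N^{-\ve}|x|). \]
This disc misses $J^*_{\sigma^\nu\g}$, so $\Delta$ misses $J^*_\g$. This proves Claim 3 and the proposition.
\end{proof}

\subsection{Proofs of results in \ref{limits}}\label{pflimits}
\noindent{\bf Proof of Theorem~\ref{genthm}:}
Let $\delta<1$ be as in Proposition~\ref{key}. In each annulus $\{2^k\le|w|\le2^{k+1}\}$, choose a set of at most $C2^{2k\delta/3}$ points which is $2^{k(1-\delta/3)}$-dense. The sum of $1-\PP(\Omega_w)$ over all the chosen points is finite. So almost surely the conclusions of Proposition~\ref{key} hold at all but finitely many of them.

Let $y\in\CC$ be large, and let $w$ be a chosen point with $|y-w|\le|y|^{1-\delta/3}$. In cases (I) and (II), the distances from $w$ to $L$ and to $J^*_\g$ differ by a factor of at most $C\log|w|$. In case (III), both are at most $C|w|^{1-\delta}$. In all cases, if $y$ belongs to one of $L$ and $J_\g^*$, then it is within $|y|^{1-\delta/4}$ of the other. Returning to $z=-1/w$, we see that $J_\g$ and $\LL$ are tangent, with exponent $\delta/5$.

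In case (I), the set $\CCI\setminus U_\g$ contains $J_\g$, and its image in the coordinate $w$ misses $\Delta$. So the same argument applies to it. Moreover, $\PP(\Omega_w)\to1$ as $w\to\infty$, and hence $\PP(z\in U_\g)\to1$ as $z\to0$.

If $|z'/z-1|$ is small, then the spherical distance between $z/\ve$ and $z'/\ve$ is small, uniformly in $\ve$. Points outside a fixed neighborhood of $0$ are sent near $\infty$ as $\ve\to0$, and both $J_\g$ and $\LL$ contain non-zero points. Tangency therefore implies that almost surely
\begin{equation}\label{haus}
d_H(\ve^{-1}J_\g,\ve^{-1}\LL)\to0\qquad(\ve\to0),
\end{equation}
where $d_H$ is the Hausdorff metric. Since $\ve^{-1}\LL$ has the same law as $\LL$, convergence in law follows.
\qed

\medskip
\noindent{\bf Proof of Theorem~\ref{slethm}:}
A linear change of time in (\ref{loewner}) does not alter $\kappa$ or the signs of the exponents. To compute these signs we may thus assume $v=1$ and $\beta=2/\kappa$. Then
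\[ \mu=\frac{4-\kappa}{2\kappa},\qquad\mu+\beta=\frac{8-\kappa}{2\kappa},\qquad d\theta=-\mu\sin2\theta\,du-\sin\theta\,dW_u. \]
The points $0$ and $\pi$ are fixed, and the two open half-circles are invariant and symmetric to each other. On $(0,\pi)$, put $\xi=\log\cot(\theta/2)$. It\^o's formula gives
\begin{equation}\label{xi}
d\xi=(\mu+\beta)\tanh\xi\,du+dW_u.
\end{equation}
The speed density of this diffusion is proportional to $(\cosh\xi)^{2(\mu+\beta)}$. So it has a stationary probability measure if and only if $\kappa>8$. In that case the measure is unique, its density in $\theta$ is proportional to $(\sin\theta)^{-8/\kappa}$, and the mean of $\cos2\theta$ is $4/(\kappa-4)$.

Thus $\int\cos2\theta\,dm>0$ for every $\kappa$ and every stationary $m$. Hence $\crad$ has the sign of $4-\kappa$, and $\crel$ has the sign of $\kappa-8$. All the statements for $\kappa\ne8$ now follow from Theorem~\ref{genthm}.

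Let $\kappa=8$, and let $w$ be non-real. We have $d\log|\im Z|=-\beta\,du$ and $d\log|Z'|=-\beta\cos2\theta\,du$. Therefore
\[ E[u]=\frac{\sin\theta_u}{\sin\theta_0}\exp\Bigl(2\beta\int_0^u\sin^2\theta_x\,dx\Bigr). \]
By (\ref{xi}), $\xi$ is a real Brownian motion. By recurrence, $\sup_uE[u]=\infty$ almost surely. The law of the process $E[\cdot]$ depends only on $\arg w$. Hence, for fixed non-real $\zeta$ and $w=\zeta/\ve$, the quantity $E^*$ tends to infinity in probability as $\ve\to0$. By statement 1 of Proposition~\ref{key}, $\dist(\zeta,\ve J_\g^*)\to0$ in probability. Applying this to finite sets of points $\zeta$ which are arbitrarily dense in $\CCI$, we obtain $\ve^{-1}J_\g\to\CCI=\LL$ in probability.
\qed

\medskip
\noindent{\bf Proof of Corollary~\ref{zoom}:}
The set $e^s\LL$ is the Loewner trace of the Brownian motion $t\mapsto e^{-s}B_{e^{2s}t}$. Brownian scaling is an ergodic flow. So Birkhoff's theorem gives (\ref{zoomeq}) with $\LL$ in place of $J_\g$, first for a countable dense set of functions $\Phi$ and then for all of them. Statement 1 follows from (\ref{haus}) and the uniform continuity of $\Phi$.

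For fixed $n$, replacing $\g$ by $\sigma^n\g$ changes the sums in (\ref{asip}) by a bounded amount. So $\sigma^n\g$ satisfies the assumptions of Theorem~\ref{genthm} with the same $(B,\beta)$, and almost surely every $J_{\sigma^n\g}$ is tangent to $\LL$. Statement 2 follows, since $J_\g=f_{\g,n}^{-1}(J_{\sigma^n\g})$ and $f_{\g,n}(z)=f_{\g,n}'(z_0)(z-z_0)+O(|z-z_0|^2)$.
\qed

\medskip
\noindent{\bf Proof of the assertion in Example~\ref{cubic}:}
Here $v=1$ and $\beta=1-b$, so $\kappa=2/(1-b)$. It remains to check (H) when $4\le\kappa<8$, that is, when $1/2\le b<3/4$. Take $\XX=\RR$. Positive numbers tend to $\infty\in F(G)$ under iteration of the first map, and negative numbers under iteration of the second. Since $b>1/4$, the polynomials $1\pm z+bz^2$ have no real zeros. Hence both parts of (H) hold.
\qed

\subsection{Proofs of results in \ref{examples}}\label{pfexamples}
\noindent{\bf Proof of Theorem~\ref{p2thm}:}
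The terms of top degree, $x^3$ and $xz^2+bz^3$, have no common zero other than the origin. So $F$ extends holomorphically to $\mathbb{P}^2$.

Let $\G=\{z+xz^2+bz^3\mid x\in[-2,2]\}$. Write $x=2\cos2\pi y$, with $y$ uniformly distributed in $[0,1]$. The law of $x$ is equivalent to Lebesgue measure on $[-2,2]$. We have $J_x=J_\g$, where $\g\in\GN$ is given by
\[ a(\g_{j+1})=2\cos(2\pi3^jy),\qquad q(\g_{j+1})=2-b+2\cos(4\pi3^jy). \]

We use the following theorem of Philipp and Stout (\cite[Chapter 3]{PS}). If positive integers $m_j$ satisfy $\inf_jm_{j+1}/m_j>1$, then on a suitable probability space there is a standard real Brownian motion which almost surely differs from $\sqrt2\sum_{j\le t}\cos(2\pi m_jy)$ by $O(t^{1/2-\lambda})$, for some $\lambda>0$. In particular, such a sum is almost surely $O(t^{2/3})$.

Hence (\ref{asip}) holds with a real $B$, $v=2$ and $\beta=2-b$. Thus $\kappa=4/(2-b)$, which lies in $(0,4)\cup(8,\infty)$. By the proof of Theorem~\ref{slethm}, we are in case (I) or (III), and Corollary~\ref{zoom} applies. Its first statement involves only $x$ and the law of $\LL$, so it holds for almost every $x$.
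\qed

\medskip
\noindent{\bf Proof of Proposition~\ref{pcb}:}
We adapt the polynomials of \cite[Example 1.4]{S1}. Let $P(y)=(1-y^2)^n$ and $x=t/\sqrt n$, where $t>1/\sqrt2$. Put
\[ h(z)=\frac{2\,(P(x+z/2)-P(x))}{P'(x)},\qquad\G=\{h(z),\,-h(-z)\}. \]
The two maps have opposite coefficients $a$ and the same coefficient $b$. Hence
\[ \kappa=\frac2{1-b/a^2},\qquad\frac b{a^2}=\frac{2P'(x)P'''(x)}{3P''(x)^2}. \]
As $n\to\infty$, we have $P(y/\sqrt n)\to e^{-y^2}$ locally uniformly in $\CC$. So, locally uniformly in $t$,
\[ |P'(x)|\to\infty,\qquad\frac b{a^2}\to\frac23\cdot\frac{4t^4-6t^2}{(2t^2-1)^2}. \]
The last function tends to $-\infty$ as $t\downarrow1/\sqrt2$, and to $2/3$ as $t\to\infty$. By the intermediate value theorem, we can choose $n$ and $t$ so that $\kappa$ has the prescribed value, $|x|\le1/2$ and $|P'(x)|\ge2$.

The finite critical values of $P$ are $0$ and $1$, and $0\le P\le1$ on $[-1,1]$. Therefore both generators map $[-1,1]$ into itself and have their finite critical values in $[-1,1]$. So $G$ is postcritically bounded, and every $J_\g$ is connected by \cite[Lemma 3.6]{S1}.
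\qed

\end{document}
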